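\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\two}{\rightrightarrows}

\begin{document}

\title[A fewest-jumps principle for percolation]{A fewest-jumps principle for percolation,\\ and sharp decay of connectivity\\ in the presence of infinite clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
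We estimate the probability that two vertices are connected in Bernoulli percolation on an arbitrary graph. Up to a small change of parameter, its logarithm is comparable to the fewest jumps leading from one vertex to the other, where a jump is an edge or a pair of vertices whose connection is not too unlikely. It follows that, on every graph, the threshold for uniform decay of connectivity equals the threshold for exponential decay, even when it lies inside the supercritical phase. The same method shows that the local survival transition of the contact process is sharp on every transitive graph: below it, the last time at which the origin is infected has an exponential tail. In both models we cut a connection at its pivotal edges and show that it can avoid having many small steps only by making big ones, which are rare.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

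\subsection{Motivation}

Some rare events can be priced by counting. If the event has to be assembled from contributions of limited effect, each with a fixed cost, then its probability is determined by the smallest number of contributions that suffices. Kerriou and M\"orters \cite{KM} call this the fewest-big-jumps principle.

One example is its use by van der Hofstad, van der Hoorn, Kerriou, Maitra and M\"orters \cite{HHKMM}. In a scale-free geometric graph of volume $n$ and tail index $\beta$, a hub adds at most about $n$ edges and appears with probability of order $n^{2-\beta}$. They prove that, for non-integer $\rho$, an excess of $\rho n$ edges has probability of order $n^{-k(\beta-2)}$, where $k=\lceil\rho\rceil$ is the fewest hubs that can supply it. The lower bound comes from planting $k$ hubs. For the upper bound the contributions are sorted by size. Small ones would have to act in large numbers, which is too expensive, and big ones are so rare that they can be counted one at a time.

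A similar picture holds for the event that two vertices are connected in percolation. The contributions are now the steps between consecutive pivotal edges, and the result is a formula of the same kind: the connection probability is exponentially small in the fewest jumps that lead from one vertex to the other. This settles two questions about models in which infinite clusters are present but given vertices are still unlikely to be connected.

The first question concerns the rate at which connectivity decays. On a transitive graph it decays exponentially for $p<p_c$ \cite{Men,AB,DT}. On an amenable transitive graph it does not decay for $p>p_c$, since the infinite cluster is unique \cite{BuK}. On a nonamenable graph there can be infinitely many infinite clusters, and decay can persist above $p_c$. Schonmann \cite{Sch} studied the thresholds for decay and for exponential decay, which we denote by $p_{\rm conn}$ and $p_{\exp}$. They satisfy
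\[
p_c\le p_{\exp}\le p_{\rm conn}\le p_u,
\]
where $p_u$ is the uniqueness threshold. The first inequality is strict for highly nonamenable graphs \cite{Sch}, and the last one can be strict as well \cite{LS}. Hutchcroft \cite{Hut} showed that $p_{\exp}$ is at least the threshold $p_{2\to2}$ for $L^2$ boundedness of the connectivity matrix. Equality in the middle is known in examples where exponential decay holds all the way up to $p_u$, such as hyperbolic tessellations \cite{Lal01} and products of a tree with an amenable Cayley graph \cite{HP}. To our knowledge it has remained open in general, even for Cayley graphs. We prove it for every graph.

The second question is the analogue for the contact process, which on nonamenable graphs can survive globally while leaving every finite set \cite{Pem}. Exponential decay below the \emph{global} survival threshold is known on $\Z^d$ \cite{BG} and on transitive graphs \cite{AJ}. The transition at the \emph{local} survival threshold is understood on regular trees. There the probability that the origin is infected at time $t$ decays exponentially below the threshold \cite{LaS,Lal99} and has a positive limit above it \cite{Zha}; see \cite[Part~I, Section~4]{Lig}. These proofs rely on the tree structure, and we know of no earlier result for general transitive graphs. We prove that on every transitive graph this probability decays exponentially below the threshold and does not tend to zero above it.

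Our argument resembles \cite{HHKMM} in the counting principle and the division into many small and few big contributions. The estimates there rest on independent vertex weights and do not apply to our steps, which are dependent; Proposition~\ref{prop:big} takes their place. Cutting a connection at its pivotal edges, and iterating the resulting differential inequality, is due to Menshikov \cite{Men}; see \cite[Section~5.2]{Gri}. Conditioning on the cluster on one side of a pivotal edge and applying the BK inequality on the other side is also a device of Aizenman and Barsky \cite{AB}. Those arguments bound a step by the probability of reaching far away, which does not tend to zero when infinite clusters exist. The new point is to bound it by the probability of reaching one given vertex.

\medskip
\noindent\textbf{Outline.} Section~\ref{sec:models} introduces the models and Section~\ref{sec:results} states the results. In Section~\ref{sec:overview} we derive the theorems from four propositions, whose proofs occupy Sections~\ref{sec:big} to~\ref{sec:contact}.

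\medskip
\noindent\textbf{Notation and tools.} We write $\N=\{1,2,\dots\}$, $x\wedge y=\min\{x,y\}$ and $\sup\emptyset=0$. For increasing events $A,B$ in a product measure on finitely many edges we use three standard facts \cite[Chapter~2]{Gri}.
\begin{itemize}
\item[$\rhd$] Harris' inequality: $\Pb(A\cap B)\ge\Pb(A)\Pb(B)$.
\item[$\rhd$] The BK inequality \cite{BK}: the probability that $A$ and $B$ are witnessed by disjoint sets of open edges is at most $\Pb(A)\Pb(B)$.
\item[$\rhd$] Russo's formula: if $p_e$ is the parameter of the edge $e$, then $p_e\,\partial\Pb(A)/\partial p_e$ is the probability that $A$ occurs and would fail if $e$ were closed.
\end{itemize}

\subsection{The models}\label{sec:models}

Let $G=(V,E)$ be a countable simple graph, directed or undirected. We assume neither symmetry nor bounded degrees unless we say so. In \emph{percolation} with parameter $p$, each edge is open independently with probability $p$. We write $x\to y$ if an open path leads from $x$ to $y$, and put
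\[
\tau_p(x,y):=\Pb_p(x\to y).
\]
Given $q\in(0,1]$ and $\kappa\in(0,1)$, we call $(x,y)$ a \emph{jump} if an edge leads from $x$ to $y$ or if $\tau_q(x,y)\ge\kappa$. The \emph{fewest number of jumps} from $x$ to $y$ is
\[
k_{q,\kappa}(x,y):=\inf\{k\ge0\colon \text{there are }x=x_0,\dots,x_k=y\text{ such that each }(x_{i-1},x_i)\text{ is a jump}\}.
\]

\smallskip
\noindent\textbf{(i) Graphs with decaying connectivity.} Let $G$ be undirected and connected, with graph distance $\dist$, and put
\[
t_p(r):=\sup\{\tau_p(x,y)\colon\dist(x,y)\ge r\}.
\]
The two thresholds from the motivation are
\[
p_{\rm conn}:=\sup\Big\{p\colon\lim_{r\to\infty}t_p(r)=0\Big\},\qquad
p_{\exp}:=\sup\Big\{p\colon\limsup_{r\to\infty}\tfrac1r\log t_p(r)<0\Big\}.
\]
If $q<p_{\rm conn}$, then jumps have bounded length, so $k_{q,\kappa}$ is comparable to $\dist$.

\smallskip
\noindent\textbf{(ii) Graphs with arbitrarily long jumps.} The Cayley graph of the free product $\Z^2*\Z_2$ consists of copies of $\Z^2$ joined in a tree-like way, and has $p_u=1$. For $q>\frac12$ and small $\kappa$, any two vertices in the same copy form a jump. Like a hub in \cite{HHKMM}, such a jump has a macroscopic effect at a fixed cost.

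\smallskip
\noindent\textbf{(iii) The contact process.} Let $G$ be undirected with bounded degrees. Infected vertices recover at rate one and infect each neighbour at rate $\lambda$. We write $\xi^x_t$ for the infected set at time $t$ when initially only $x$ is infected. If $G$ is transitive, we fix a vertex $o$ and define the local survival threshold
\[
\lambda_{\rm loc}:=\inf\{\lambda\colon\Pb_\lambda(o\in\xi^o_t\text{ for arbitrarily large }t)>0\}.
\]

\subsection{Main results}\label{sec:results}

Throughout, ${\sf c}:=10^{-8}$. We have not optimised this value.

\begin{thm}[Fewest jumps]\label{thm:fewest}
Let $G$ be any graph as above, $q\in(0,1]$ and $\eps\in(0,1]$. Put $p=\e^{-\eps}q$ and $\kappa={\sf c}\eps^2$. Then, for all $x,y\in V$ and with $k=k_{q,\kappa}(x,y)$,
\[
\tau_q(x,y)\ge(\kappa\wedge q)^k\qquad\text{and}\qquad\tau_p(x,y)\le\exp(1-{\sf c}\eps^3k).
\]
\end{thm}

\begin{remark}[The non-uniqueness phase]
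On a Cayley graph, $k_{q,\kappa}$ is the word metric of a possibly infinite generating set. If $q<p_u$, then $\inf_{x,y}\tau_q(x,y)=0$ by \cite{LS}, so this metric is unbounded by the first inequality. The second inequality therefore gives exponential decay in an unbounded invariant metric for every $p<p_u$, including Example~(ii).
\end{remark}

Our second result specialises the principle to Example~(i).

\begin{thm}[Sharp decay of connectivity]\label{thm:decay}
On every connected undirected graph, $p_{\exp}=p_{\rm conn}$. Moreover, for $p>p_{\exp}$,
\[
\lim_{r\to\infty}t_p(r)\ge{\sf c}\,(p-p_{\exp})^2.
\]
\end{thm}

\begin{remark}[Comparison with classical sharpness]
On $\Z^d$ the limit is $\theta(p)^2$, where $\theta$ is the percolation probability. Theorem~\ref{thm:decay} then reduces to exponential decay below $p_c$ and the mean-field lower bound for $\theta$. That bound is attained in high dimensions \cite{HS}, so the exponent two cannot be improved.
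\end{remark}

Our third result concerns Example~(iii).

\begin{thm}[Sharpness of the local survival transition]\label{thm:contact}
\leavevmode
\begin{enumerate}
\item[(a)] Let $G$ have bounded degrees. If $\sup_{x,y}\Pb_\lambda(y\in\xi^x_t)\to0$ as $t\to\infty$, then $\sup_{x,y}\Pb_{\lambda'}(y\in\xi^x_t)$ decays exponentially in $t$ for every $\lambda'<\lambda$.
\item[(b)] Let $G$ be transitive and locally finite. For $\lambda<\lambda_{\rm loc}$ there are $C,\gamma>0$ such that
\[
\Pb_\lambda(o\in\xi^o_s\text{ for some }s\ge t)\le C\e^{-\gamma t}\qquad\text{for all }t\ge0.
\]
For $\lambda>\lambda_{\rm loc}$ we have $\limsup_{t\to\infty}\Pb_\lambda(o\in\xi^o_t)>0$.
\end{enumerate}
\end{thm}

In particular, $\lambda_{\rm loc}$ is also the threshold at which the expected total time of infection at the origin becomes infinite.

\section{Overview and proof strategies}\label{sec:overview}

\subsection{Fewest jumps: Strategy and proof of Theorems \ref{thm:fewest} and \ref{thm:decay}}

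Let $H$ be a finite graph, directed or undirected, whose edges are open independently with possibly different probabilities. Fix vertices $a,z$. On the event $a\to z$, an edge is \emph{pivotal} if every open path from $a$ to $z$ uses it. All simple open paths from $a$ to $z$ traverse the pivotal edges in the same order and direction (see Lemma~\ref{lem:split}). We denote them by $e_1,\dots,e_N$, where $e_i$ is traversed from $v_i$ to $u_i$, and put $u_0:=a$ and $v_{N+1}:=z$. The \emph{steps} of the connection are the $N+1$ pairs
\[
(u_0,v_1),\ (u_1,v_2),\ \dots,\ (u_N,v_{N+1}).
\]
We write $u\two v$ if there are two edge-disjoint open paths from $u$ to $v$. By Menger's theorem this holds whenever $u\ne v$ and $u\to v$ without a pivotal edge.

By Russo's formula, a connection with many steps becomes much less likely when the parameter is lowered. Our task is therefore to show that it cannot get by with a few big steps.

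\medskip
\noindent\textbf{Step 1. Big steps are rare.} We measure progress by a \emph{level function} $\ell$ from the vertices of $H$ to $[0,\infty)$. The \emph{rise} of a pair $(u,v)$ is $\ell(v)-\ell(u)$. For a set $\cR$ of pairs with positive rise, let $U(\cR)$ be the Lebesgue measure of the union of the intervals $[\ell(u),\ell(v)]$ over all steps $(u,v)\in\cR$.

We also fix a set $F$ of edges and write $N_F$ for the number of pivotal edges in $F$. We write $u\to_F v$ if $u\to v$ and the last pivotal edge of this connection exists, lies in $F$ and ends at $v$. The set $F$ is needed only for the contact process; for percolation, $F=\emptyset$ and $\beta=0$ below.

\begin{prop}\label{prop:big}
Let $r>0$ and $\alpha,\beta\ge0$, and let $\cR$ be a set of pairs with rise in $(0,2r)$. Suppose that, for every $(u,v)\in\cR$ and every induced subgraph $H'$ of $H$ containing $u$ and $v$,
\begin{equation}\label{eq:hyp}
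\Pb(u\two v\text{ in }H')\le\alpha\,\Pb(u\to v\text{ in }H')+\beta\,\Pb(u\to_F v\text{ in }H').
\end{equation}
If $\Pb(a\to z)>0$, then, for every integer $m\ge0$,
\[
\E[U(\cR)\mid a\to z]\le3r\,\E\Big[\frac{N+1}{m+1}+3m\big(\alpha(N+1)+\beta N_F\big)\,\Big|\,a\to z\Big].
\]
\end{prop}

We prove Proposition~\ref{prop:big} in Section~\ref{sec:big} by cutting the levels into blocks of length $r$. If a big step starts in a block, then either more than $m$ steps start there, or one of the first $m$ is big. These two possibilities give the two terms.

\medskip
\noindent\textbf{Step 2. A long connection has many steps.} Summing over dyadic values of $r$ gives a lower bound on the expected number of pivotal edges, and hence a differential inequality. To state its integrated form, consider functions $f_s\colon\N\to[0,1]$, indexed by $s\in[0,1]$, such that $f_s(n)$ is nonincreasing in both $s$ and $n$. Put
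\[
\Sigma_s(n):=1+\sum_{r=1}^n\sqrt{f_s(r)}.
\]
For $K\ge1$ we say that the family has \emph{property $M(K)$} if, for all $0\le s<s'\le1$ and $n\in\N$,
\begin{equation}\label{eq:M}
f_{s'}(n)\le f_s(n)\exp\Big(-(s'-s)\Big(\frac{n}{K\Sigma_s(n)}-1\Big)\Big).
\end{equation}
A \emph{gauge} on $G$ is a function $d\colon V\times V\to\{0,1,\dots,\infty\}$ that vanishes on the diagonal, satisfies the triangle inequality, and has $d(x,y)\le1$ whenever an edge leads from $x$ to $y$. It need not be symmetric.

\begin{prop}\label{prop:perc}
For every gauge $d$ and every $q\in(0,1]$, the functions
\[
f_s(n):=\sup\{\tau_{q\e^{-s}}(x,y)\colon d(x,y)\ge n\}
\]
have property $M(24)$.
\end{prop}

The proof is in Section~\ref{sec:perc}.

\medskip
\noindent\textbf{Step 3. Smallness at one scale implies exponential decay.} The last step is deterministic. It is a quantitative version of Menshikov's iteration, which we prove in Section~\ref{sec:iter}.

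\begin{prop}\label{prop:iter}
Suppose that $(f_s)$ has property $M(K)$. Let $\eps\in(0,1]$ and $R\in\N$. If $f_0(R)\le(\eps/(51K))^2$, then
\[
f_\eps(n)\le\exp\Big(1-\frac{\eps^3n}{2400K^3R}\Big)\qquad\text{for all }n\in\N.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:fewest}]
If $k=\infty$, there is no path from $x$ to $y$, and the case $k=0$ is trivial. So let $k\in\N$. For the lower bound, choose $k$ jumps leading from $x$ to $y$. Each of them is connected with $\Pb_q$-probability at least $\kappa\wedge q$, and Harris' inequality gives the claim.

For the upper bound, note that $d:=k_{q,\kappa}$ is a gauge. A pair with $d\ge2$ is not a jump, so the functions of Proposition~\ref{prop:perc} satisfy
\[
f_0(2)\le\kappa\le\big(\eps/(51\cdot24)\big)^2.
\]
We apply Proposition~\ref{prop:iter} with $K=24$ and $R=2$. Since $4800\cdot24^3\le1/{\sf c}$, it gives $\tau_p(x,y)\le f_\eps(k)\le\exp(1-{\sf c}\eps^3k)$.
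\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Clearly $p_{\exp}\le p_{\rm conn}$. Let $q>p_{\exp}$, and let $\eps\in(0,1]$ be such that $p:=\e^{-\eps}q>p_{\exp}$. Suppose that $t_q(R)<{\sf c}\eps^2$ for some $R\in\N$. Then, for $\kappa={\sf c}\eps^2$, every jump has length at most $R$, so $k_{q,\kappa}\ge\dist/R$. Theorem~\ref{thm:fewest} shows that $t_p$ decays exponentially, which contradicts $p>p_{\exp}$.

Hence $t_q(R)\ge{\sf c}\eps^2$ for all $R$. We may let $\eps$ increase to $1\wedge\log(q/p_{\exp})$, which is at least $q-p_{\exp}$. This proves the lower bound, and with it $p_{\rm conn}\le p_{\exp}$.
\end{proof}

\subsection{Local survival: Strategy and proof of Theorem \ref{thm:contact}}

For the contact process we use time as the level function, and we lower the parameter by slowing infections and speeding up recoveries.

\begin{prop}\label{prop:contact}
Let $G$ have degrees at most $D$, let $\lambda>0$, and put $\Lambda:=\max\{1,2D\lambda\}$. Let $\Pb^s$ be the law of the contact process with infection rate $\lambda\e^{-s}$ and recovery rate $\e^s$. Then the functions
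\[
f_s(n):=\sup_{x,y\in V}\ \sup_{t\ge n}\ \Pb^s(y\in\xi^x_t)
\]
have property $M(48\Lambda^2)$.
\end{prop}

We prove Proposition~\ref{prop:contact} in Section~\ref{sec:contact} by applying Proposition~\ref{prop:big} to a time discretisation, with estimates that are uniform in the mesh.

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
For (a), choose $\eps\in(0,1]$ with $\lambda\e^{-2\eps}\ge\lambda'$. By assumption $f_0(n)\to0$, so Propositions~\ref{prop:contact} and~\ref{prop:iter} show that $f_\eps$ decays exponentially. Under $\Pb^\eps$ the process is the contact process with parameter $\lambda\e^{-2\eps}$ run at speed $\e^\eps$. Monotonicity in the parameter completes the proof.

For (b), put $g_\lambda(t):=\Pb_\lambda(o\in\xi^o_t)$. By the Markov property, monotonicity and self-duality,
\[
g_\lambda(2t)\ge\Pb_\lambda(y\in\xi^o_t)\,\Pb_\lambda(o\in\xi^y_t)=\Pb_\lambda(y\in\xi^o_t)^2 .
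\]
By transitivity and (a) we deduce the implication
\begin{equation}\label{eq:impl}
g_\lambda(t)\to0\quad\Longrightarrow\quad g_{\lambda'}\text{ decays exponentially for all }\lambda'<\lambda.
\end{equation}
Moreover, an infected vertex stays infected for one unit of time with probability at least $\e^{-1}$. The strong Markov property therefore gives, for every parameter $\lambda$ and every $t\ge0$,
\begin{equation}\label{eq:last}
\Pb_\lambda(o\in\xi^o_s\text{ for some }s\ge t)\le\e\sum_{j\ge1}g_\lambda(t+j).
\end{equation}
If $\lambda<\lambda_{\rm loc}$, then $g_{\lambda_1}(t)\to0$ for $\lambda_1\in(\lambda,\lambda_{\rm loc})$, and the first claim follows from \eqref{eq:impl} and \eqref{eq:last}. If $\lambda>\lambda_{\rm loc}$ and $g_\lambda(t)\to0$, then the same two statements rule out local survival at every $\lambda'\in(\lambda_{\rm loc},\lambda)$, a contradiction.
\end{proof}

\subsection{Discussion: Why we lower the parameter}

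The change of parameter cannot be avoided. On $\Z^2$ at $p=\frac12$ the function $t_p$ tends to zero, but not exponentially fast. The uniformity in the definition of $t_p$ matters too, because a big step can occur anywhere along a connection. Where connectivity fails to decay uniformly, as in Example~(ii), Theorem~\ref{thm:fewest} identifies the metric that has to replace the graph distance.

\section{Big steps are rare: Proof of Proposition \ref{prop:big}}\label{sec:big}

\subsection{Splitting at a pivotal edge}

For a set $S$ of vertices, we write $H[S]$ and $H\setminus S$ for the subgraphs induced by $S$ and by its complement.

\begin{lem}\label{lem:split}
Let $e$ be an edge that can be traversed from $v$ to $u$. Let $S$ be the set of vertices that can be reached from $a$ by open paths avoiding $e$. Let $T$ be the set of vertices from which $z$ can be reached by open paths avoiding $e$. The following are equivalent.
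\begin{enumerate}
\item[(i)] $a\to z$, and $e$ is pivotal and traversed from $v$ to $u$.
\item[(ii)] $v\in S$, $u,z\notin S$, the edge $e$ is open, and $u\to z$ in $H\setminus S$.
\item[(iii)] $u\in T$, $v,a\notin T$, the edge $e$ is open, and $a\to v$ in $H\setminus T$.
\end{enumerate}
In this case the pivotal edges after $e$ are those of the connection $u\to z$ in $H\setminus S$. The pivotal edges before $e$ are those of $a\to v$ in $H[S]$, and also those of $a\to v$ in $H\setminus T$.
\end{lem}

\begin{proof}
No open edge other than $e$ leaves $S$. If $z\notin S$, a simple open path from $a$ to $z$ must therefore leave $S$ through $e$, and it cannot return to $S$. So these paths are exactly the concatenations of a simple open path in $H[S]$ from $a$ to the endpoint of $e$ in $S$, the open edge $e$, and a simple open path in $H\setminus S$ from the other endpoint to $z$. This proves all statements about $S$. Reversing the direction of all edges gives those about $T$.
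\end{proof}

For a fixed set $S_0$, the event $\{S=S_0\}$ depends only on the edges other than $e$ that have an endpoint in $S_0$. It is thus independent of the configuration in $H\setminus S_0$. The same holds for $T$.

\subsection{A single big step}

The next lemma bounds the probability that one designated step is big. For a set $B$ of vertices put
\[
M_B:=\#\{0\le i\le N\colon v_{i+1}\in B\},\qquad M_B^F:=\#\{1\le i\le N\colon e_i\in F,\ u_i\in B\}.
\]

\begin{lem}\label{lem:single}
Let $A,B$ be sets of vertices, and let $\cR\subseteq A\times B$ be a set of pairs of distinct vertices satisfying \eqref{eq:hyp}. Then, for every $j\in\N$,
\[
\Pb\big(a\to z,\text{ and the $j$th step starting in $A$ exists and lies in }\cR\big)\le\E\big[\alpha M_B+\beta M_B^F;\,a\to z\big].
\]
\end{lem}

\begin{proof}
For an induced subgraph $H'$ and vertices $u,v$ in it, put
\[
w(u,v;H'):=\alpha\,\mathbf 1\{u\to v\text{ in }H'\}+\beta\,\mathbf 1\{u\to_F v\text{ in }H'\}.
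\]
Let $\cE(v;H')$ be the event that $a\to v$ in $H'$ and that the \emph{last} step of this connection is the $j$th one starting in $A$ and lies in $\cR$. We first show that
\begin{equation}\label{eq:laststep}
\Pb(\cE(v;H'))\le\E[w(a,v;H')].
\end{equation}

If $j=1$ and $a\in A$, then $\cE(v;H')$ forces $(a,v)\in\cR$ and $a\two v$ in $H'$, so \eqref{eq:laststep} follows from \eqref{eq:hyp}.

Otherwise, on $\cE(v;H')$ the last step is preceded by a pivotal edge $e$, traversed from some $x$ to some $u$ with $(u,v)\in\cR$. Let $S$ be the set of vertices reachable from $a$ in $H'$ without using $e$. For each choice of $(e,x,u)$ and each set $S_0$ with $x\in S_0$ and $u,v\notin S_0$, define
\[
\cG:=\{S=S_0,\ e\text{ is open, and exactly $j-1$ steps of $a\to x$ in $H'[S_0]$ start in }A\}.
\]
This event is independent of the configuration in $H'\setminus S_0$. By Lemma~\ref{lem:split}, Menger's theorem and \eqref{eq:hyp}, summing over all these choices,
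\[
\Pb(\cE(v;H'))\le\sum\Pb(\cG)\,\Pb(u\two v\text{ in }H'\setminus S_0)\le\sum\E\big[\mathbf 1_{\cG}\,w(u,v;H'\setminus S_0)\big].
\]
Consider the event $\cG\cap\{u\to v\text{ in }H'\setminus S_0\}$. On it, $a\to v$ in $H'$, and $e$ is the pivotal edge that precedes the $j$th step starting in $A$. These events are therefore disjoint for different choices of $(e,x,u,S_0)$. On each of them we also have $w(u,v;H'\setminus S_0)=w(a,v;H')$, by Lemma~\ref{lem:split} and because $u\ne v$. This proves \eqref{eq:laststep}.

We now decompose the event in the lemma according to where the designated step ends. If it is the last step, then $z\in B$, and \eqref{eq:laststep} bounds the probability by $\E[w(a,z;H)]$.

Otherwise the step is followed by a pivotal edge $e$, traversed from some $v\in B$ to some $u$. Let $T$ be as in Lemma~\ref{lem:split}. We sum over $(e,v,u)$ and over the sets $T_0$ with $u\in T_0$ and $a,v\notin T_0$. Independence and \eqref{eq:laststep} bound the probability by
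\[
\sum\Pb(T=T_0,\,e\text{ open})\,\Pb(\cE(v;H\setminus T_0))\le\sum\E\big[\mathbf 1\{T=T_0,\,e\text{ open}\}\,w(a,v;H\setminus T_0)\big].
\]
By Lemma~\ref{lem:split}, the right-hand side together with the contribution of the last step equals
\[
\E\Big[\sum_{i=0}^N\mathbf 1\{v_{i+1}\in B\}\big(\alpha+\beta\,\mathbf 1\{i\ge1,\ e_i\in F,\ u_i=v_{i+1}\}\big);\,a\to z\Big].
\]
This is at most $\E[\alpha M_B+\beta M_B^F;\,a\to z]$.
\end{proof}

\subsection{Many steps or one big step}

\begin{proof}[Proof of Proposition~\ref{prop:big}]
For integers $i\ge0$ put
\[
A_i:=\{v\colon ir\le\ell(v)<(i+1)r\},\qquad B_i:=\{v\colon ir\le\ell(v)<(i+3)r\}.
\]
Let $Z_i$ be the number of steps starting in $A_i$, and let $\cE_i$ be the event that one of them lies in $\cR$. Such a step ends in $B_i$, and its interval is contained in $[ir,(i+3)r)$. Hence
\[
U(\cR)\le3r\sum_{i\ge0}\mathbf 1_{\cE_i}.
\]
On $\cE_i$, either $Z_i\ge m+1$, or one of the first $m$ steps starting in $A_i$ lies in $\cR$. We apply Markov's inequality to the first case, and Lemma~\ref{lem:single} with the set $\cR\cap(A_i\times B_i)$ to the second. This gives
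\[
\Pb(\cE_i\mid a\to z)\le\E\Big[\frac{Z_i}{m+1}+m\big(\alpha M_{B_i}+\beta M^F_{B_i}\big)\,\Big|\,a\to z\Big].
\]
Now $\sum_iZ_i=N+1$. Every vertex lies in at most three of the sets $B_i$, so $\sum_iM_{B_i}\le3(N+1)$ and $\sum_iM^F_{B_i}\le3N_F$. Summing over $i$ completes the proof.
\end{proof}

\section{Counting pivotal edges: Proof of Proposition \ref{prop:perc}}\label{sec:perc}

Monotonicity of $f_s(n)$ in both variables is clear. Fix $0\le s<s'\le1$, $n\in\N$ and vertices $a,z$ with $d(a,z)\ge n$. Let $H$ be a finite subgraph of $G$ containing a path from $a$ to $z$; if there is none, then $\tau_p(a,z)=0$ for all $p$. We consider percolation on $H$ with a parameter $p\in(0,q\e^{-s}]$, and use the level function
\[
\ell(v):=d(a,v)\wedge n.
\]
It is integer-valued, with $\ell(a)=0$ and $\ell(z)=n$. By the triangle inequality, the rise of a pair $(u,v)$ is at most $d(u,v)$.

Let $r\le n$ be a power of two, including $r=1$, and let $\cR_r$ be the set of pairs with rise in $[r,2r)$. For $(u,v)\in\cR_r$ and any subgraph $H'$ of $H$, the BK inequality gives
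\[
\Pb_p(u\two v\text{ in }H')\le\Pb_p(u\to v\text{ in }H')^2\le f_s(r)\,\Pb_p(u\to v\text{ in }H').
\]
So \eqref{eq:hyp} holds with $\alpha=f_s(r)$ and $\beta=0$. Note that $f_s(r)\ge\tau_{q\e^{-s}}(a,z)>0$. Proposition~\ref{prop:big} with $m=\lfloor f_s(r)^{-1/2}\rfloor$ yields
\begin{equation}\label{eq:Uperc}
\E_p[U(\cR_r)\mid a\to z]\le12\,r\sqrt{f_s(r)}\;\E_p[N+1\mid a\to z].
\end{equation}

The sequence $\ell(u_0),\ell(v_1),\ell(u_1),\dots,\ell(v_{N+1})$ starts at $0$ and ends at $n$. Every point of $(0,n)$ is therefore crossed upwards by a pivotal edge or by a step. Pivotal edges have rise at most one, so
\begin{equation}\label{eq:cover}
n\le N+\sum_{r=2^i\le n}U(\cR_r).
\end{equation}
Every nonincreasing function $\varphi\ge0$ satisfies
\begin{equation}\label{eq:dyadic}
\sum_{r=2^i\le n}r\,\varphi(r)\le2\sum_{r=1}^n\varphi(r).
\end{equation}
Taking conditional expectations in \eqref{eq:cover} and using \eqref{eq:Uperc} and \eqref{eq:dyadic}, we obtain $n\le24\,\Sigma_s(n)\,\E_p[N+1\mid a\to z]$. Russo's formula now gives
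\[
p\,\frac{\mathrm d}{\mathrm dp}\log\Pb_p(a\to z\text{ in }H)=\E_p[N\mid a\to z]\ge\frac{n}{24\,\Sigma_s(n)}-1.
\]
We integrate with respect to $\log p$, from $p=q\e^{-s'}$ to $p=q\e^{-s}$. Letting $H$ increase to $G$ and taking the supremum over $a,z$ proves \eqref{eq:M} with $K=24$. \qed

\section{From small to exponentially small: Proof of Proposition \ref{prop:iter}}\label{sec:iter}

We use the three thirds of $[0,\eps]$ to obtain polynomial, stretched exponential and exponential decay in turn.

\medskip
\noindent\textbf{Polynomial decay.} Put $L:=\lceil(50K/\eps)^2\rceil$. Then $L\le(51K/\eps)^2$, so $f_0(R)\le1/L$. Define
\[
n_j:=2^jLR,\qquad s_0:=0,\qquad s_{j+1}:=s_j+\frac{3K}{\sqrt{2^jL}}.
\]
Summing the geometric series gives $s_j\le11K/\sqrt L\le\eps/3$ for all $j$. We show by induction that
\begin{equation}\label{eq:ind}
f_{s_j}(r)\le R/r\qquad\text{for }1\le r\le n_j.
\end{equation}
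For $j=0$ this is trivial if $r\le R$, and follows from $f_0(R)\le1/L$ otherwise. If \eqref{eq:ind} holds for some $j$, then
\[
\Sigma_{s_j}(n_j)\le1+2\sqrt{Rn_j}\le3\sqrt{Rn_j}.
\]
Since $\sqrt L\ge12K$, it follows that
\[
\frac{n_j}{K\Sigma_{s_j}(n_j)}-1\ge\frac{\sqrt{2^jL}}{3K}-1\ge\frac{\sqrt{2^jL}}{4K}.
\]
By \eqref{eq:M} we get $f_{s_{j+1}}(n_j)\le\e^{-3/4}R/n_j\le R/n_{j+1}$. Monotonicity in both variables now gives \eqref{eq:ind} for $j+1$. We conclude that $f_{\eps/3}(r)\le R/r$ for all $r\in\N$.

\medskip
\noindent\textbf{Stretched exponential decay.} The last bound gives $\Sigma_{\eps/3}(n)\le3\sqrt{Rn}$ for all $n$. By \eqref{eq:M},
\[
f_{2\eps/3}(n)\le\exp\Big(\frac13-\frac{\eps}{9K}\sqrt{\frac nR}\Big).
\]

\medskip
\noindent\textbf{Exponential decay.} Consequently, for all $n$,
\[
\Sigma_{2\eps/3}(n)\le1+\e^{1/6}\int_0^\infty\exp\Big(-\frac{\eps}{18K}\sqrt{\frac rR}\Big)\,\mathrm dr=1+648\,\e^{1/6}\,\frac{K^2R}{\eps^2}\le\frac{800K^2R}{\eps^2}.
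\]
A last application of \eqref{eq:M}, with $s=2\eps/3$ and $s'=\eps$, proves the proposition. \qed

\section{The contact process: Proof of Proposition \ref{prop:contact}}\label{sec:contact}

\subsection{Discretising time}

Monotonicity of $f_s(n)$ follows from the graphical construction. Fix $0\le s<s'\le1$, $n\in\N$, a time $t\ge n$, vertices $x,y$, and a finite connected subgraph $G_0$ of $G$ containing them. Let $h=t/I$ for a large integer $I$, and let $\vartheta\in[\e^{-s'},\e^{-s}]$.

The directed graph $H$ has vertices $(x',i)$, where $x'\in G_0$ and $0\le i\le I$. We call $ih$ the \emph{time} of $(x',i)$. There are two kinds of edges.
\begin{itemize}
\item[$\rhd$] \emph{Vertical} edges lead from $(x',i)$ to $(x',i+1)$ and are open with probability $1-h/\vartheta$.
\item[$\rhd$] \emph{Diagonal} edges lead from $(x',i)$ to $(y',i+1)$, where $y'$ is a neighbour of $x'$ in $G_0$, and are open with probability $\vartheta\lambda h$.
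\end{itemize}
We take $I$ so large that $h\le1$, these probabilities lie in $(0,1)$, and $H$ contains a path from $a:=(x,0)$ to $z:=(y,I)$. Let $F$ be the set of diagonal edges, and let the level of a vertex be the minimum of its time and $n$.

The sets of sites reached from a given vertex at successive times form a Markov chain on the subsets of $G_0$. Its transition matrix is $\mathrm{Id}+hQ+O(h^2)$, where $Q$ generates the contact process on $G_0$ with infection rate $\vartheta\lambda$ and recovery rate $1/\vartheta$. Hence, as $h\to0$, the connection probabilities in $H$ converge to the infection probabilities of that process, uniformly over times in $[0,t]$.

For real $r\le t$, let $\varphi_h(r)$ be the largest value of $\Pb(u\to v)$, computed at $\vartheta=\e^{-s}$, over pairs for which the time of $v$ exceeds that of $u$ by at least $r$. It is positive and nonincreasing, and equals one for $r\le0$. By the convergence just noted, continuity in time, and monotonicity in the underlying graph,
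\begin{equation}\label{eq:limit}
\limsup_{h\to0}\varphi_h(r-2h)\le f_s(r)\qquad\text{for }r=1,\dots,n.
\end{equation}

\subsection{Double connections need diagonal edges}

A pivotal vertical edge contributes only about $h$ to Russo's formula. To compensate, we use that a double connection has to branch at its start and merge at its end. Put $b:=D\lambda h$.

\begin{lem}\label{lem:double}
Suppose that the time of $v$ exceeds that of $u\ne v$ by at least $r\ge0$. Then \eqref{eq:hyp} holds for the pair $(u,v)$ with
\[
\alpha=2b^2\varphi_h(r-2h),\qquad\beta=b\,\varphi_h(r-2h).
\]
\end{lem}

\begin{proof}
All events refer to $H'$, and we write $\varphi=\varphi_h(r-2h)$. Suppose that there are two edge-disjoint open paths from $u$ to $v$. They have at least two edges each, since $H$ has no parallel edges. Only one vertical edge leaves $u$, so one of the paths, say $\pi$, starts with a diagonal edge. Only one vertical edge enters $v$, so either $\pi$ or the other path ends with a diagonal edge.

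By a union bound over the first and last edge, an open path from $u$ to $v$ that starts and ends diagonally exists with probability at most $b^2\varphi$. Similarly, one that starts diagonally exists with probability at most $b\varphi$. Let $\mathcal D$ be the event that some open path from $u$ to $v$ ends diagonally. The BK inequality gives
\[
\Pb(u\two v)\le b^2\varphi\,\Pb(u\to v)+b\varphi\,\Pb(\mathcal D).
\]
On $\mathcal D$, let $e$ be the last edge of such a path. If $e$ is pivotal, then $u\to_F v$. Otherwise $e$ is open and $u\to v$ without using $e$, and these two events are independent. Summing over the at most $D$ choices of $e$, we get
\[
\Pb(\mathcal D)\le\Pb(u\to_F v)+b\,\Pb(u\to v),
\]
which proves the lemma.
\end{proof}

\subsection{The differential inequality}

Put $W:=h(N+1)+N_F$ and $\overline W:=\E[W\mid a\to z]$. As $2b\le\Lambda h$, the constants of Lemma~\ref{lem:double} satisfy
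\[
\alpha(N+1)+\beta N_F\le\Lambda^2h\,\varphi\,W,\qquad\text{where }\varphi=\varphi_h(r-2h).
\]
Let $r\le n$ be a power of two and let $\cR_r$ be the set of pairs with rise in $[r,2r)$. The times of such a pair differ by at least $r$. Proposition~\ref{prop:big} with $m=\lfloor1/(h\sqrt\varphi)\rfloor$ therefore gives
\[
\E[U(\cR_r)\mid a\to z]\le3r\big(\sqrt\varphi+3\Lambda^2\sqrt\varphi\big)\overline W\le12\Lambda^2r\sqrt{\varphi_h(r-2h)}\;\overline W.
\]
Let $\cR_0$ be the set of pairs with rise in $(0,1)$. The same computation, with blocks of length one and $\varphi=1$, gives $\E[U(\cR_0)\mid a\to z]\le12\Lambda^2\overline W$.

Pivotal edges have rise at most $h$. As in \eqref{eq:cover},
\[
n\le hN+U(\cR_0)+\sum_{r=2^i\le n}U(\cR_r).
\]
Taking conditional expectations and using \eqref{eq:dyadic}, we obtain
\begin{equation}\label{eq:W}
n\le24\Lambda^2\,\Sigma^h\,\overline W,\qquad\text{where }\Sigma^h:=1+\sum_{r=1}^n\sqrt{\varphi_h(r-2h)}.
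\end{equation}

The logarithmic derivative $\vartheta\,\partial_\vartheta\log p_e$ equals one for a diagonal edge, and equals $h/(\vartheta-h)\ge h$ for a vertical edge. Also $W\le1+2\big(N_F+h(N-N_F)\big)$. By Russo's formula and \eqref{eq:W},
\[
\vartheta\,\frac{\mathrm d}{\mathrm d\vartheta}\log\Pb(a\to z)\ge\E\big[N_F+h(N-N_F)\,\big|\,a\to z\big]\ge\frac{\overline W-1}2\ge\frac{n}{48\Lambda^2\Sigma^h}-1.
\]
The right-hand side does not depend on $\vartheta$. We integrate with respect to $\log\vartheta$ over $\vartheta\in[\e^{-s'},\e^{-s}]$ and let $h\to0$, noting that $\limsup_{h\to0}\Sigma^h\le\Sigma_s(n)$ by \eqref{eq:limit}. Then we let $G_0$ increase to $G$. The result is
\[
\Pb^{s'}(y\in\xi^x_t)\le\Pb^{s}(y\in\xi^x_t)\exp\Big(-(s'-s)\Big(\frac{n}{48\Lambda^2\Sigma_s(n)}-1\Big)\Big).
\]
We may assume that $x$ and $y$ lie in the same component of $G$, as we did, since otherwise both probabilities vanish. Taking the supremum over $x,y$ and $t\ge n$ proves the proposition. \qed

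\subsection*{Concluding remarks on complete convergence}

Above $\lambda_{\rm loc}$ we have shown that the infection probability at the origin has a positive upper limit. Complete convergence, which holds on regular trees \cite{Zha}, would require a positive lower limit. Our argument does not give this: it needs the infection probability to be small at all large times, since a big step can have any duration. We leave open whether complete convergence holds for all $\lambda>\lambda_{\rm loc}$ on every transitive graph.

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108:489--526, 1987.
\bibitem{AJ} M.~Aizenman and P.~Jung. On the critical behavior at the lower phase transition of the contact process. \emph{ALEA} 3:301--320, 2007.
\bibitem{BK} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22:556--569, 1985.
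\bibitem{BG} C.~Bezuidenhout and G.~Grimmett. Exponential decay for subcritical contact and percolation processes. \emph{Ann. Probab.} 19:984--1009, 1991.
\bibitem{BuK} R.~M.~Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121:501--505, 1989.
\bibitem{DT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343:725--745, 2016.
\bibitem{Gri} G.~Grimmett. \emph{Percolation}. Second edition, Springer, 1999.
\bibitem{HS} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} 128:333--391, 1990.
\bibitem{HHKMM} R.~van der Hofstad, P.~van der Hoorn, C.~Kerriou, N.~Maitra and P.~M\"orters. Condensation in scale-free geometric graphs with excess edges. Preprint arXiv:2405.20425, 2024.
\bibitem{Hut} T.~Hutchcroft. The $L^2$ boundedness condition in nonamenable percolation. \emph{Electron. J. Probab.} 25, 2020.
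\bibitem{HP} T.~Hutchcroft and M.~Pan. Dimension jump at the uniqueness phase transition for percolation in $T\times\Z^d$. Preprint, 2024.
\bibitem{KM} C.~Kerriou and P.~M\"orters. The fewest-big-jumps principle and an application to random graphs. Preprint arXiv:2206.14627, 2022.
\bibitem{Lal99} S.~P.~Lalley. Growth profile and invariant measures for the weakly supercritical contact process on a homogeneous tree. \emph{Ann. Probab.} 27:206--225, 1999.
\bibitem{Lal01} S.~P.~Lalley. Percolation clusters in hyperbolic tessellations. \emph{Geom. Funct. Anal.} 11:971--1030, 2001.
\bibitem{LaS} S.~P.~Lalley and T.~Sellke. Limit set of a weakly supercritical contact process on a homogeneous tree. \emph{Ann. Probab.} 26:644--657, 1998.
\bibitem{Lig} T.~M.~Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.
\bibitem{LS} R.~Lyons and O.~Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27:1809--1836, 1999.
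\bibitem{Men} M.~V.~Menshikov. Coincidence of critical points in percolation problems. \emph{Soviet Math. Dokl.} 33:856--859, 1986.
\bibitem{Pem} R.~Pemantle. The contact process on trees. \emph{Ann. Probab.} 20:2089--2116, 1992.
\bibitem{Sch} R.~H.~Schonmann. Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. \emph{Comm. Math. Phys.} 219:271--322, 2001.
\bibitem{Zha} Y.~Zhang. The complete convergence theorem of the contact process on trees. \emph{Ann. Probab.} 24:1408--1443, 1996.
\end{thebibliography}

\end{document}
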